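\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Frac}{\operatorname{Frac}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Cyclotomic twists of Rankin--Selberg $L$-functions]{On dual exponential maps and non-vanishing of cyclotomic twists of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be newforms of weight at least two whose weights differ by an odd number greater than one. Let $p\geq5$ be a good prime at which both are regular. We prove that the central value of $L(f\otimes g\otimes\chi,s)$ is non-zero for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor, with no assumption on the slopes at $p$. The proof rests on a lower bound for dual exponential maps on tensor powers of local Iwasawa cohomology, valid for all de Rham representations.
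\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Rohrlich \cite{Ro84,Ro88} proved that only finitely many twists of the $L$-function of a newform by characters of $p$-power conductor vanish at the centre. It is a basic problem to extend this to $L$-functions of higher degree. In degree four, Radziwi\l\l\ and Yang \cite{RY} obtain infinitely many non-vanishing twists by analytic methods, but they average over the conductor and cannot confine it to the powers of one prime.

There is a $p$-adic approach when the $L$-function also has a non-central critical value. If $p$ is ordinary, the $p$-adic $L$-function is bounded. The non-central values show that it is non-zero, so it has finitely many zeros. This argument was carried out for $\mathrm{GL}_{2n}$ by Dimitrov, Januszewski and Raghuram \cite{DJR}, and for $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ by Januszewski \cite{Ja}. Rockwood \cite{Roc} treats a special non-ordinary case, in which plus and minus $p$-adic $L$-functions exist.

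Let now $f$ and $g$ be cuspidal newforms of weights $k>l\geq2$, levels $N_f,N_g$ and arbitrary characters. Fix embeddings of $\overline\QQ$ into $\mathbb C$ and $\overline\QQ_p$. The critical points of $L(f\otimes g\otimes\chi,s)$ are the integers $l\leq s\leq k-1$, and the centre is $(k+l-1)/2$. The centre is one of several critical points exactly when $k-l$ is odd and at least $3$. In that case the Euler product converges absolutely at $k-1$, so
\begin{equation}\label{noncentral}
L(f\otimes g\otimes\chi,k-1)\neq0\quad\text{for all }\chi.
\end{equation}
The bounded measures of Panchishkin \cite{Pa} and Hida \cite{Hi} therefore give the following.

\begin{theorem}[{\cite{Pa,Hi}}]\label{thm:ord}
Suppose that $k-l\geq3$ is odd, and that $f$ is ordinary at a prime $p\geq5$ not dividing $N_fN_g$. Then $L(f\otimes g\otimes\chi,\frac{k+l-1}2)\neq0$ for all but finitely many $\chi$ of $p$-power conductor.
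\end{theorem}

If $f$ has slope $a>0$, the $p$-adic $L$-function is only known to be $O(\log^{2a})$. For $a<\frac12$ one still gets infinitely many non-vanishing twists. For $a\geq\frac12$, a non-zero function of this growth can vanish at every central twist, and the argument gives nothing.

\subsection{Main results}

We remove the condition on the slope. Call a newform of level prime to $p$ \emph{regular at $p$} if its Hecke polynomial at $p$ has distinct roots. This is expected to hold always, and is known in weight two \cite{CE}.

\begin{theorem}\label{thm:main}
Suppose that $k-l\geq3$ is odd. Let $p\geq5$ be a prime not dividing $N_fN_g$ at which $f$ and $g$ are regular. Then
\[
L\Bigl(f\otimes g\otimes\chi,\frac{k+l-1}2\Bigr)\neq0
\]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{theorem}

We replace the finiteness of zeros by a local theorem. Let $p$ be odd. Write $\Gamma=\mathrm{Gal}(\QQ(\mu_{p^\infty})/\QQ)=\Delta\times\Gamma_1$, let $\kappa$ be the cyclotomic character, and let $\gamma\in\Gamma_1$ satisfy $\kappa(\gamma)=u:=1+p$. Fix a character $\theta$ of $\Delta$. For $\zeta\in\mu_{p^\infty}$ and $n\in\ZZ$, let $(\zeta,n)$ be the character of $\Gamma$ which is $\theta$ on $\Delta$ and sends $\gamma$ to $\zeta u^n$. It equals $\chi_{\zeta,n}\kappa^n$ for a Dirichlet character $\chi_{\zeta,n}$ of $p$-power conductor.

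Let $V$ be a de Rham representation of $G_{\QQ_p}$. We can specialize a class in $H^1_\Iw(\QQ_p,V)$ to $H^1(\QQ_p,V\otimes(\zeta,n)^{-1})$ and then apply the Bloch--Kato dual exponential map. We denote this composite, and also its tensor powers, by $\exp^*_{\zeta,n}$.

\begin{theorem}\label{thm:key}
Let $\nu\geq1$ and $z\in H^1_\Iw(\QQ_p,V)^{\otimes\nu}$. Let $j<n$ be integers such that $V$ has no Hodge--Tate weight in $(j,n]$. Then, for all but finitely many $\zeta$,
\[
\exp^*_{\zeta,j}(z)=0\iff\exp^*_{\zeta,n}(z)=0.
\]
\end{theorem}

\begin{remark}
It is essential that $z$ is bounded. Multiplication by a logarithm would kill all values at $j$ and none at $n$. It is also essential for us to allow $\nu>1$, since the $L$-values correspond to $2\times2$ determinants of dual exponentials.
\end{remark}

The next result links this to $L$-values.

\begin{theorem}\label{thm:tensor}
In the situation of Theorem \ref{thm:main}, suppose that $f$ is not ordinary at $p$. For each $\theta$ there are a crystalline representation $W$ without Hodge--Tate weights in $[l,k-2]$ and an element $z\in H^1_\Iw(\QQ_p,W)^{\otimes2}$ with the following property. For $l-1\leq n\leq k-2$ and all but finitely many $\zeta$,
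\[
\exp^*_{\zeta,n}(z)=0\iff L(f\otimes g\otimes\chi_{\zeta,n}^{-1},n+1)=0.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:ord} we may assume that $f$ is not ordinary. Take $z$ as in Theorem \ref{thm:tensor}. By \eqref{noncentral}, $\exp^*_{\zeta,k-2}(z)\neq0$ for almost all $\zeta$. By Theorem \ref{thm:key}, the same holds at $j=(k+l-3)/2$. As $\theta$ and $\zeta$ vary, $\chi_{\zeta,j}$ runs through all characters of $p$-power conductor.
\end{proof}

Theorem \ref{thm:key} also applies to the Selmer groups of arbitrary geometric representations. Let $\omega$ be the Teichm\"uller character.

\begin{theorem}\label{thm:selmer}
Let $p$ be odd and $M$ a number field. Let $W$ be a $p$-adic representation of $G_M$ which is unramified almost everywhere and de Rham above $p$. Let $j$ be an integer with $\Fil^jD_\dR(M_v,W)=\Fil^0D_\dR(M_v,W)$ for all $v\mid p$. Then
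\[
\dim H^1_f(M,W\otimes\chi)=\dim H^1_f(M,W(j)\otimes\omega^{-j}\chi)
\]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{theorem}

Thus the generic vanishing of central Selmer groups in a cyclotomic tower follows from their generic vanishing at any other critical point, whatever the reduction at $p$.

\begin{remark}
All these results need two critical points. They say nothing about the case $k-l=1$ or about abelian varieties.
\end{remark}

We prove Theorem \ref{thm:key} in \S\ref{sec:local} by showing that a normalization of $\exp^*_{\zeta,j}(z)$ is either zero or bounded away from zero (Theorem \ref{thm:gap}). The starting point is the explicit reciprocity law of Cherbonnier and Colmez \cite{CC99}. We then form a determinant of successive twists of $z$ and bound it from below using Appendix \ref{sec:series}. The closest earlier result that we know concerns $\nu=1$: it is Berger's theorem on universal norms \cite{Be05}, which extends work of Perrin-Riou. Theorem \ref{thm:tensor} is proved in \S\ref{sec:RS}. It uses the Beilinson--Flach classes of \cite{KLZ,LZ16} and the relations between them found by B\"uy\"ukboduk, Lei, Loeffler and Venkat \cite{BLLV}.

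\subsection{Notation}

We normalize $|p|=p^{-1}$ and $\ord(p)=1$. Vectors and matrices carry the maximum norm. Representations have coefficients in a finite extension $E\subset\overline\QQ_p$ of $\QQ_p$, which we enlarge when twisting. Tensor powers are taken over $E$. The Hodge--Tate weight of $\kappa$ is $1$.

Fix compatible primitive $p^m$-th roots of unity $\epsilon_m$. Put $K_m=\QQ_p(\epsilon_m)$, $N_m=p^{m-1}(p-1)$ and $r_m=|\epsilon_m-1|=p^{-1/N_m}$. For $b\in\ZZ_p^\times$, let $\sigma_b=\kappa^{-1}(b)$.

The characters $x$ of $\Gamma$ with $x|_\Delta=\theta$ form an open unit disc with coordinate $X=x(\gamma)-1$. Let $\cH$ be its ring of analytic functions over $E$, and let $\Lambda=\cO_E[[X]][1/p]$. \emph{From now on, Iwasawa cohomology means its $\theta$-part.} This is a finitely generated module over the principal ideal domain $\Lambda$.

Let $F$ be a Laurent series over $E$ converging on an annulus $\rho_0\leq|X|<1$. We write $|F|_\rho$ for its norm on the circle of radius $\rho$, and $F(\zeta,n)$ for its value at $X=\zeta u^n-1$. We say that $F$ has \emph{order} $\leq a$ if $|F|_{r_m}\ll p^{am}$. The series of order $\leq0$ are the bounded ones, and as $\rho_0$ varies they form a field. For $w\geq0$ we set
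\[
\log_w=\prod_{i=0}^{w-1}\log\bigl(u^{-i}(1+X)\bigr).
\]
Its zeros are the points $(\zeta,n)$ with $0\leq n<w$, all simple, and $|\log_w|_{r_m}\asymp p^{wm}$.

All estimates are meant for $\zeta$ of sufficiently large order. The implied constants may depend on the representations, classes and integers $n,j$ considered, but never on $\zeta$ or $m$.

\section{Dual exponential maps in the cyclotomic tower}\label{sec:local}

This section contains the proofs of Theorems \ref{thm:key} and \ref{thm:selmer}. Let $V$ be a de Rham representation of dimension $d$. Here and in \S\ref{sec:RS}, $\zeta$ has order $p^{m-1}$, so that $\chi_{\zeta,n}$ has conductor $p^m$.

\subsection{Evaluation maps}

Let $D^\dagger(V)$ be the overconvergent $(\varphi,\Gamma)$-module of $V$ \cite{CC98}, in the variable $T$. We identify $H^1_\Iw(\QQ_p,V)$ with the $\theta$-part of $D^\dagger(V)^{\psi=1}$ \cite[Thm.~II.1.3, Prop.~III.3.2]{CC99}. Fix a basis $e_1,\dots,e_d$ of the module attached to a stable lattice of $V$. For $\rho$ close to $1$, set $\|\sum F_ie_i\|_\rho=\max|F_i|_\rho$. Let $D_m$ be the module of sections on the circle $|T|=r_m$, with the norm $\|\cdot\|_{r_m}$. Fix a sufficiently large $m_0$.

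\begin{lemma}\label{lem:norms}
For $\sigma\in\Gamma$ and $m\geq m'\geq m_0$, the maps
\[
\sigma:D_m\to D_m,\qquad\varphi^{m-m'}:D_{m'}\to D_m,\qquad\psi^{m-m'}:D_m\to D_{m'}
\]
have norms bounded independently of $\sigma$, $m$ and $m'$.
\end{lemma}

\begin{proof}
On functions we have $|\sigma F|_\rho=|F|_\rho$, $|\varphi F|_\rho=|F|_{\rho^p}$ and $|\psi F|_{\rho^p}\leq\rho^{1-p}|F|_\rho$. Consider the matrix of $\varphi$, its inverse, and the matrices of all $\sigma$. Their entries have integral coefficients. They are uniformly bounded on $|T|=r_{m_0}$, since $\Gamma$ is compact. By log-convexity, their norms on $|T|=\rho\geq r_{m_0}$ are at most $\rho^{-N}$ for a fixed $N$. The claim follows because $\prod_mr_m>0$.
\end{proof}

Choose a basis $\mathbf d_1,\dots,\mathbf d_d$ of $D_\dR(V)$ such that, for every $n$, the space $\Fil^{-n}D_\dR(V)$ is spanned by the $\mathbf d_a$ with $w_a\leq n$. Here $w_1\leq\dots\leq w_d$ are the Hodge--Tate weights. For $m\geq m_0$ there are $\Gamma$-equivariant maps
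\[
\iota_m=\varphi^{-m}:D_m\to\Fil^0\bigl(K_m((t))\otimes_{\QQ_p}D_\dR(V)\bigr)=\bigoplus_a(K_m\otimes E)[[t]]\,t^{w_a}\mathbf d_a.
\]
They are semilinear for $1+T\mapsto\epsilon_m\exp(t/p^m)$ and satisfy $\iota_{m+1}\varphi=\iota_m$. The $\iota_m(e_i)$ form a basis of the target \cite[\S5]{Be02}. We write
\[
\iota_m(y)=\sum_a\sum_{n\geq w_a}y_{a,n}t^n\mathbf d_a,\qquad s_{m,a}(y)=y_{a,w_a}.
\]

For $\chi$ of conductor $p^m$, let $\pi_\chi:K_m\otimes E\to\overline\QQ_p$ be the $E$-linear map with $\pi_\chi\circ\sigma=\chi(\sigma)\pi_\chi$ and $\pi_\chi(\epsilon_m)=1$. It kills $K_{m-1}\otimes E$. Its restriction to $\epsilon_mK_{m-1}\otimes E$ depends only on $\chi|_{\Gamma_1}$. We define a continuous map $\ev_{\zeta,n}:D_m\to\overline\QQ_p^{\,d}$ by
\[
\ev_{\zeta,n}(y)_a=
\begin{cases}
p^{m(n-w_a)}\,\pi_{\chi_{\zeta,n}}(y_{a,n})&\text{if }w_a\leq n,\\
0&\text{otherwise.}
\end{cases}
\]
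For $x=(\zeta,n)$ it satisfies $\ev_{\zeta,n}\circ\,\sigma=x(\sigma)\ev_{\zeta,n}$ and $\ev_{\zeta,n}\circ\,\varphi=0$.

Let $z\in H^1_\Iw(\QQ_p,V)$. The reciprocity law \cite[Thm.~IV.2.1]{CC99} states that, for large $m$, the coefficient of $t^n$ in $p^{-m}\iota_m(z)$ is the dual exponential of the image of $z$ in $H^1(K_m,V(-n))$. We view $\exp^*_{\zeta,n}(z)$ in $\overline\QQ_p\otimes\Fil^{-n}D_\dR(V)$ by means of a Gauss sum. Then \emph{the coordinates of $\ev_{\zeta,n}(z)$ are those of $\exp^*_{\zeta,n}(z)$, multiplied by non-zero numbers independent of $z$.}

\begin{lemma}\label{lem:approx}
Put $E'=E(\epsilon_{m_0})$. Let $z\in H^1_\Iw(\QQ_p,V)$ and $1\leq a\leq d$. For each $\zeta$ there is $R\in\cO_{E'}[[X]][1/p]$, with coefficients bounded independently of $\zeta$, such that for every $n\geq w_a$
\[
\bigl|(n-w_a)!\,\ev_{\zeta,n}(z)_a-R(\zeta,n)\bigr|\ll p^{-m}.
\]
\end{lemma}

\begin{proof}
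Let $m\geq2m_0$ and $\chi=\chi_{\zeta,n}$. Define $\pi_\zeta':K_{m_0}\otimes E\to E'$ by $\pi'_\zeta(b)=\pi_\chi(\epsilon_mb)$. It sends $\epsilon_{m_0}^c$ to $\chi(1+p^{m-m_0})^c$, so it is an $E$-algebra homomorphism independent of $n$.

For $y\in D_{m_0}$ we have $\iota_m((1+T)\varphi^{m-m_0}y)=\epsilon_m\exp(t/p^m)\iota_{m_0}(y)$. Hence
\begin{equation}\label{eq:leading}
\begin{split}
\ev_{\zeta,n}\bigl((1+T)\varphi^{m-m_0}y\bigr)_a
&=\sum_{i=0}^{n-w_a}\frac{p^{mi}\,\pi'_\zeta(y_{a,w_a+i})}{(n-w_a-i)!}\\
&=\frac{\pi'_\zeta(s_{m_0,a}(y))}{(n-w_a)!}+O\bigl(p^{-m}\|y\|_{r_{m_0}}\bigr),
\end{split}
\end{equation}
where the error term is a bound for the absolute value. Now let $b$ run through representatives of $(\ZZ/p^{m-m_0})^\times$. Then
\begin{equation}\label{eq:decomp}
z=\varphi\psi(z)+\sum_b\sigma_b\bigl((1+T)\varphi^{m-m_0}z_b\bigr),\qquad z_b=\psi^{m-m_0}\bigl((1+T)^{-1}\sigma_b^{-1}z\bigr).
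\end{equation}
Since $\|z\|_{r_m}\ll1$, the $z_b$ are bounded in $D_{m_0}$ by Lemma \ref{lem:norms}. We take $R(x)=\sum_b\pi'_\zeta(s_{m_0,a}(z_b))\,x(\sigma_b)$.
\end{proof}

\subsection{Twisting}

We next express the passage from $n$ to $n-1$ by a matrix of analytic functions. The first step of the proof is the usual argument for the freeness of $D^{\psi=0}$; compare \cite[Thm.~3.1.1]{KPX}.

\begin{proposition}\label{prop:twist}
There are matrices $A(\zeta,n)\in M_d(\overline\QQ_p)$, and a matrix $U$ of Laurent series of order $\leq1$, with the following properties.
\begin{enumerate}
\item For each $z\in H^1_\Iw(\QQ_p,V)$ there is a vector $Q_z$ of bounded Laurent series with $\ev_{\zeta,n}(z)=A(\zeta,n)Q_z(\zeta,n)$.
\item We have $A(\zeta,n-1)=A(\zeta,n)U(\zeta,n)$.
\item For each $n\geq w_d$, the matrix $A(\zeta,n)$ is invertible and $\|A(\zeta,n)^{-1}\|\ll1$.
\end{enumerate}
\end{proposition}

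\begin{proof}
Put $\gamma'=\sigma_{1+p^q}$. Take $q\geq1$ so large that the reduction of the matrix of $\gamma'$ modulo a uniformizer of $E$ is congruent to $1$ modulo $T^2$. We have $\gamma'(T)/T\equiv1$ modulo $(p,T^2)$. So there is $\rho_1<1$ with $\|(\gamma'-1)y\|_\rho\leq\rho^2\|y\|_\rho$ for all $\rho\geq\rho_1$.

Let $\tau=(1+T)\gamma'-1$. Then $\|\tau y-Ty\|_\rho\leq\rho^2\|y\|_\rho$. On the sections over any closed annulus or circle in $\rho_1\leq|T|<1$, the operator $\tau$ is therefore invertible, and
\[
\|\tau^iy-T^iy\|_\rho\leq\rho^{i+1}\|y\|_\rho\qquad(i\in\ZZ).
\]
Thus $\sum F_i(T)e_i\mapsto\sum F_i(\tau)e_i$ differs from the identity by a strict contraction. It follows that every section has a unique expression
\begin{equation}\label{eq:tau}
y=\sum_iF_i(\tau)e_i,\qquad\text{and}\qquad\max_i|F_i|_\rho=\|y\|_\rho.
\end{equation}
By uniqueness, this also holds on half-open annuli.

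For $y\in D_{m-q}$, put $\Psi_{\zeta,n}(y)=\ev_{\zeta,n}((1+T)\varphi^qy)$. Let $A(\zeta,n)$ have the columns $\Psi_{\zeta,n}(e_i)$. Let $\xi\in\ZZ_p[[X]]$ be the function $x\mapsto x(\gamma')-1$. Near the boundary it satisfies $|\xi|=|X|^{p^{q-1}}$. So composition with $\xi$ preserves orders, and $|\xi(\zeta,n)|=r_{m-q}$. From $(1+T)\varphi^q(\tau y)=(\gamma'-1)((1+T)\varphi^qy)$ we get, for $y$ as in \eqref{eq:tau},
\begin{equation}\label{eq:Psi}
\Psi_{\zeta,n}(y)=A(\zeta,n)\cdot\bigl(F_i(\xi(\zeta,n))\bigr)_i.
\end{equation}

For (1), decompose $z$ as in \eqref{eq:decomp}, with $q$ in place of $m-m_0$. The finitely many components $z_b$ lie in $D^\dagger(V)$, so their coordinates in \eqref{eq:tau} are bounded. Now apply \eqref{eq:Psi}.

For (2), note that $\iota_m(\log(1+T))=t/p^m$. The definition of $\ev$ then gives
\[
\Psi_{\zeta,n-1}(y)=\Psi_{\zeta,n}\bigl(p^{-q}\log(1+T)\,y\bigr).
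\]
Here we use that $\chi_{\zeta,n}$ and $\chi_{\zeta,n-1}$ agree on $\Gamma_1$. Apply \eqref{eq:Psi} to the elements $p^{-q}\log(1+T)e_i$, whose coordinates in \eqref{eq:tau} have order $\leq1$.

For (3), let $A'$ have the columns $\Psi_{\zeta,n}(\varphi^{m-q-m_0}e_i)$. By Lemma \ref{lem:norms}, \eqref{eq:tau} and \eqref{eq:Psi}, we have $A'=A(\zeta,n)A''$ with $\|A''\|\ll1$. By \eqref{eq:leading},
\[
A'=\operatorname{diag}\bigl(1/(n-w_a)!\bigr)\cdot\pi'_\zeta(S)+O(p^{-m}),\qquad S=\bigl(s_{m_0,a}(e_i)\bigr)_{a,i}\in\mathrm{GL}_d(K_{m_0}\otimes E).
\]
There are only finitely many possibilities for $\pi'_\zeta$. Hence $A'$ has a bounded inverse, and so does $A(\zeta,n)$.
\end{proof}

\subsection{The lower bound}

We extend $\ev_{\zeta,n}$ to $\nu$-th tensor powers. Its values are supported on the index set
\[
J_n=\{(a_1,\dots,a_\nu):w_{a_i}\leq n\text{ for all }i\}.
\]
Part (1) of the next theorem is a congruence between twists, of the kind used by Manin and by Perrin-Riou \cite{PR}. The main point is part (2).

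\begin{theorem}\label{thm:gap}
Let $z\in H^1_\Iw(\QQ_p,V)^{\otimes\nu}$ and $j,n\in\ZZ$.
\begin{enumerate}
\item We have $\|\ev_{\zeta,n}(z)\|\ll1$. For $\mathbf a\in J_j\cap J_n$ we have
\[
|\ev_{\zeta,n}(z)_{\mathbf a}|\ll\max\bigl(|\ev_{\zeta,j}(z)_{\mathbf a}|,\,p^{-m}\bigr).
\]
\item There is $c>0$ such that, for almost all $\zeta$, either $\ev_{\zeta,j}(z)=0$ or $\|\ev_{\zeta,j}(z)\|\geq c$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write $z$ as a sum of pure tensors, and form the corresponding sum of products of the series in Lemma \ref{lem:approx}. We obtain a series $R$ over $E'$, with coefficients bounded independently of $\zeta$, such that
\[
\prod_i(n-w_{a_i})!\cdot\ev_{\zeta,n}(z)_{\mathbf a}=R(\zeta,n)+O(p^{-m})
\]
whenever $\mathbf a\in J_n$. The claim follows from Lemma \ref{lem:cong}.

(2) Write $y_n=\ev_{\zeta,n}(z)$, $\mathbf A=A^{\otimes\nu}$ and $\mathbf U=U^{\otimes\nu}$. By Proposition \ref{prop:twist}(1), there is a vector $Q_0$ of bounded series with $y_n=\mathbf A(\zeta,n)Q_0(\zeta,n)$. Define
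\[
Q_{i+1}(X)=\mathbf U(X)\,Q_i\bigl(u^{-1}(1+X)-1\bigr).
\]
These vectors converge on a common annulus, and each has finite order. By Proposition \ref{prop:twist}(2),
\begin{equation}\label{eq:transport}
y_{n-i}=\mathbf A(\zeta,n)\,Q_i(\zeta,n)\qquad(i\geq0).
\end{equation}

Let $r$ be the largest size of a non-zero minor of the matrix with columns $Q_0,Q_1,\dots$. We may assume $r\geq1$. Let $F$ be such a minor, formed from the columns $i_1,\dots,i_r$. Choose $n_0\geq\max(w_d,j+i_1,\dots,j+i_r)$. For each $n\geq n_0$, \eqref{eq:transport}, Proposition \ref{prop:twist}(3) and part (1) give
\[
\|Q_i(\zeta,n)\|\ll\|y_{n-i}\|\ll1.
\]
In particular $F(\zeta,n)$ is bounded. By Proposition \ref{prop:series}, for almost every $\zeta$ we can choose $n\geq n_0$ in a fixed finite set such that $|F(\zeta,n)|\gg1$.

All minors of size $r+1$ vanish, so $Q_{n-j}(\zeta,n)=\sum_sb_sQ_{i_s}(\zeta,n)$ for some scalars $b_s$. Cramer's rule gives $|b_s|\ll\|Q_{n-j}(\zeta,n)\|\ll\|y_j\|$. By \eqref{eq:transport},
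\[
y_j=\sum_sb_s\,y_{n-i_s}.
\]
The left side is supported on $J_j$, and $J_j\subseteq J_{n-i_s}$. We take the coordinates in $J_j$ and apply (1). This yields
\[
\|y_j\|\ll\|y_j\|\cdot\max\bigl(\|y_j\|,p^{-m}\bigr).
\]
For large $m$, it follows that $y_j=0$ or $\|y_j\|\gg1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
The hypothesis says that $J_j=J_n$. If one of $\ev_{\zeta,j}(z)$ and $\ev_{\zeta,n}(z)$ vanishes, the other has norm $\ll p^{-m}$ by Theorem \ref{thm:gap}(1). For large $m$ it then vanishes by Theorem \ref{thm:gap}(2).
\end{proof}

\subsection{Selmer groups}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
By Shapiro's lemma we may assume $M=\QQ$. For each $\theta$, we have to compare the twists $W\otimes x^{-1}$ for $x=(\zeta,0)$ and $x=(\zeta,-j)$. Let $\Sigma$ consist of $p$, $\infty$ and the ramified primes. Let $H^i$ be the Iwasawa cohomology of $W$ for $G_{\QQ,\Sigma}$.

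The following hold for almost all $\zeta$ and both choices of $x$.
\begin{itemize}
\item The torsion submodules of $H^1$ and $H^2$ are not supported at $x$. So $H^1(G_{\QQ,\Sigma},W\otimes x^{-1})$ is the specialization of $H^1$ at $x$, and has dimension $\operatorname{rank}_\Lambda H^1$.
\item For each prime $\ell\in\Sigma\setminus\{p\}$, the local $H^0$ and $H^2$ of $W\otimes x^{-1}$ vanish. Hence so does the local $H^1$.
\item We have $D_\cris(W^*(1)\otimes x)=0$. So the local condition at $p$ is $H^1_f=H^1_g=\ker\exp^*$ \cite[\S3.8]{BK}.
\end{itemize}
The Selmer group therefore has dimension $\operatorname{rank}_\Lambda H^1-e(x)$, where $e(x)$ is the dimension of the span of $\exp^*_x(H^1)$.

Fix generators of $H^1$. We have $e(x)\geq\nu$ if and only if $\exp_x^*$ is non-zero on one of the alternating tensors formed from $\nu$ of their localizations at $p$. There are finitely many such tensors. By Theorem \ref{thm:key}, $e(\zeta,0)=e(\zeta,-j)$ for almost all $\zeta$.
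\end{proof}

\section{Rankin--Selberg convolutions}\label{sec:RS}

We now prove Theorem \ref{thm:tensor}, and keep its hypotheses. Put $h=k-1$ and $h'=l-1$.

\subsection{Regulator maps and Beilinson--Flach classes}

Let $V_f,V_g$ be Deligne's representations. Their duals have Hodge--Tate weights $\{0,h\}$ and $\{0,h'\}$. So $V=V_f^*\otimes V_g^*$ has the weights $0<h'<h<h+h'$.

Choose a basis $\xi_f,\eta_f$ of $D_\cris(V_f^*)$ with $\xi_f\in\Fil^0$, and likewise for $g$. In \S\ref{sec:local} we take
\[
\mathbf d_1=\xi_f\otimes\xi_g,\quad\mathbf d_2=\xi_f\otimes\eta_g,\quad\mathbf d_3=\eta_f\otimes\xi_g,\quad\mathbf d_4=\eta_f\otimes\eta_g.
\]
Let $\lambda\in\{\alpha,\beta\}$ be a root of the Hecke polynomial of $f$ at $p$, and let $\mu$ be a root of that of $g$. A prime denotes the other root. We enlarge $E$ to contain all four roots.

Let $v_\lambda\in D_\cris(V_f)$ and $v_\mu\in D_\cris(V_g)$ be corresponding $\varphi$-eigenvectors. Since $f$ is not ordinary, weak admissibility shows that $\xi_f$ is not a $\varphi$-eigenvector. So we may normalize $\langle\xi_f,v_\lambda\rangle=1$. If $g$ is not ordinary, we normalize $v_\mu$ in the same way.

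The module $H=H^1_\Iw(\QQ_p,V)$ is free of rank $4$, because the Frobenius eigenvalues have odd weight. Pairing Perrin-Riou's regulator with $v_\lambda\otimes v_\mu$ gives a $\Lambda$-linear map $C_{\lambda\mu}:H\to\cH$. We use three standard properties; see \cite{PR}, \cite[\S4]{LLZ} and \cite[Thm.~B.5]{LZ14}.
\begin{itemize}
\item[(R1)] The values of $C_{\lambda\mu}$ have order $\leq\ord(\lambda\mu)$.
\item[(R2)] For $n\geq0$ and $\zeta\neq1$, the value $C_{\lambda\mu}(z)(\zeta,n)$ equals $(\lambda\mu)^{-m}\langle\exp^*_{\zeta,n}(z),v_\lambda\otimes v_\mu\rangle$ times a non-zero factor independent of $z$, $\lambda$ and $\mu$.
\item[(R3)] The determinant of the four maps $C_{\lambda\mu}$ on a basis of $H$ is $\prod_a\log_{w_a}$ times a non-zero element of $\Frac\Lambda$.
\end{itemize}
The analogous statements hold for the two maps $C_\lambda$ on the free rank two module $H^1_\Iw(\QQ_p,V_f^*)$.

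Let $N\subseteq H$ be the image of global Iwasawa cohomology. We write $\doteq$ for equality up to a factor in $E^\times$. The following theorem collects the known results that we need.

\begin{theorem}[{\cite{LZ16,BLLV,Lo,GPR}}]\label{thm:BF}
For each pair $(\lambda,\mu)$ with $\ord\mu<h'$ there is a class $B_{\lambda\mu}\in\cH\otimes_\Lambda N$, with coordinates of order $\leq\ord(\lambda\mu)$. These classes have the following properties.
\begin{enumerate}
\item We have $C_{\lambda\mu}(B_{\lambda\mu})=0$.
\item For $h'\leq n<h$ and almost all $\zeta$, the function $C_{\lambda\mu'}(B_{\lambda\mu})$ vanishes at $(\zeta,n)$ if and only if $L(f\otimes g\otimes\chi_{\zeta,n}^{-1},n+1)=0$.
\item For $0\leq n<h$ and $\zeta\neq1$, the class $\lambda^mB_{\lambda\mu}(\zeta,n)$ is independent of $\lambda$.
\item If $g$ is not ordinary, then $C_{\lambda\mu'}(B_{\lambda\mu})\doteq C_{\lambda\mu}(B_{\lambda\mu'})$ and $C_{\lambda'\mu}(B_{\lambda\mu})\doteq C_{\lambda\mu}(B_{\lambda'\mu})$.
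\end{enumerate}
\end{theorem}

The classes are the localizations of those in \cite[Thm.~5.4.2]{LZ16}. Statement (1) and the reciprocity law are \cite[Thms.~7.1.2 and 7.1.5]{LZ16}. The latter identifies $C_{\lambda\mu'}(B_{\lambda\mu})$ with $\log_{h'}$ times the $p$-adic Rankin--Selberg $L$-function, up to a non-zero element of $\Frac\Lambda$. This form of it, and (4), are in \cite[\S3.6]{BLLV}.

At ramified critical characters, the $p$-adic $L$-function is a non-zero multiple of the imprimitive complex $L$-value. For ordinary $g$ this is \cite[Thm.~6.3 and \S2]{Lo}. In general it is the interpolation property of the three-variable function of \cite{GPR}, which builds on work of Urban and of Andreatta and Iovita. That function agrees with the one of \cite[\S9]{LZ16}, since the crystalline points at which both interpolate are Zariski dense. The Euler factors which distinguish the imprimitive $L$-function from the primitive one vanish for only finitely many $\chi$. This gives (2).

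Statement (3) is \cite[Lem.~3.4.3]{BLLV}. That paper assumes $g$ non-ordinary throughout. The proof of the lemma only deforms the stabilization $g_\mu$ in a Coleman family, so it applies whenever $\ord\mu<h'$.

\subsection{The case where $g$ is ordinary}

We use a signed decomposition in the manner of B\"uy\"ukboduk and Lei \cite{BL}.

\begin{proof}[Proof of Theorem \ref{thm:tensor} for ordinary $g$]
Let $\mu$ be the unit root, and let $y_1,y_2$ be a basis of $H^1_\Iw(\QQ_p,V_f^*)$. Define $B^1,B^2\in\Frac\cH\otimes N$ by
\[
B_{\lambda\mu}=C_\lambda(y_1)B^1+C_\lambda(y_2)B^2\qquad(\lambda=\alpha,\beta).
\]
Solve these equations by Cramer's rule. By (R3), the denominator is $\log_h$ up to $(\Frac\Lambda)^\times$. The numerators are
\[
\pm\bigl(C_\beta(y_i)B_{\alpha\mu}-C_\alpha(y_i)B_{\beta\mu}\bigr).
\]
They have order $\leq\ord(\alpha\beta)=h$. By (R2) and Theorem \ref{thm:BF}(3), they vanish at $(\zeta,n)$ for $0\leq n<h$ and $\zeta\neq1$. So the $B^i$ have finitely many poles and bounded norms on the circles $|X|=r_m$. Hence $aB^i\in N$ for some non-zero $a\in\Lambda$.

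Take $W=V_f^*\oplus V$ and $z=y_1\otimes aB^1+y_2\otimes aB^2$. Let $h'\leq n<h$ and $a(\zeta,n)\neq0$. Then $\exp^*_{\zeta,n}(z)$ lies in the span of $\xi_f\otimes\xi_f\otimes D_\cris(V_g^*)$. It therefore vanishes if and only if it pairs to zero with both $v_\alpha\otimes v_\alpha\otimes v_\mu$ and $v_\alpha\otimes v_\alpha\otimes v_{\mu'}$. By (R2), this means that $C_{\alpha\mu}(B_{\alpha\mu})$ and $C_{\alpha\mu'}(B_{\alpha\mu})$ vanish at $(\zeta,n)$. We conclude by Theorem \ref{thm:BF}(1) and (2).
\end{proof}

\subsection{The case where $g$ is not ordinary}

All four classes $B_{\lambda\mu}$ now exist. By \eqref{noncentral} and Theorem \ref{thm:BF}(2),
\begin{equation}\label{eq:nz}
C_{\lambda\mu'}(B_{\lambda\mu})(\zeta,h-1)\neq0\quad\text{for all $\lambda,\mu$ and almost all }\zeta.
\end{equation}
Under hypotheses on non-vanishing and on the Galois image, \cite[Thm.~A]{BLLV} derives the four classes from one element of $\Frac\cH\otimes\bigwedge^2N$. We follow that argument, but dispense with these hypotheses and show that the coefficient lies in $\Frac\Lambda$.

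\begin{lemma}
The module $N$ is free of rank two.
\end{lemma}

\begin{proof}
The matrix of $C_{\alpha\mu},C_{\alpha\mu'}$ on $B_{\alpha\mu},B_{\alpha\mu'}$ is antidiagonal, and its determinant is non-zero by \eqref{eq:nz}. So $N$ has rank at least two.

The representation $V^*(1)$ is a Tate twist of the one attached to the complex conjugate forms, which satisfy the same hypotheses. So the image of its global Iwasawa cohomology also has rank at least two, on every component. Local Iwasawa cohomology away from $p$ is torsion. By global reciprocity, the two images are therefore orthogonal under the non-degenerate local pairing at $p$. As $H$ has rank four, the lemma follows.
\end{proof}

Let $z_1,z_2$ be a basis of $N$, and put $z=z_1\otimes z_2-z_2\otimes z_1$. For pairs of roots $I,J$, set
\[
P_{I,J}=C_I(z_1)C_J(z_2)-C_I(z_2)C_J(z_1).
\]

\begin{lemma}\label{lem:nondeg}
Fix $n$. The following hold for almost all $\zeta$.
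\begin{enumerate}
\item If $n\geq h'$, then $\ev_{\zeta,n}(z)_{(1,2)}\neq0$.
\item If $n\geq0$, then $\ev_{\zeta,n}(z_i)_1\neq0$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $P_{\alpha\mu,\alpha\mu'}$ divides, in $\cH$, the determinant in the previous proof. So $\ev_{\zeta,h-1}(z)\neq0$ for almost all $\zeta$, by \eqref{eq:nz} and (R2). Up to sign, the only non-zero coordinate of this tensor has index $(1,2)$. Theorem \ref{thm:gap}(2) gives $|\ev_{\zeta,h-1}(z)_{(1,2)}|\gg1$.

The entries of this determinant are bounded, so also $\max_i|\ev_{\zeta,h-1}(z_i)_1|\gg1$. Theorem \ref{thm:gap}(1) transfers both lower bounds from $h-1$ to the stated values of $n$.
\end{proof}

\begin{lemma}\label{lem:connect}
We have $P_{\alpha\mu,\beta\mu}\neq0$ for at least one of the two roots $\mu$.
\end{lemma}

\begin{proof}
Suppose that both functions vanish. For $\zeta$ of large order, the vectors $\exp^*_{\zeta,h}(z_i)$ span a plane $Y\subset\langle\mathbf d_1,\mathbf d_2,\mathbf d_3\rangle$, by Lemma \ref{lem:nondeg}(1). By (R2), contraction with $v_\mu$ is not injective on $Y$, for either root $\mu$. Since $\langle\xi_g,v_\mu\rangle\neq0$, its kernel on $\langle\mathbf d_1,\mathbf d_2,\mathbf d_3\rangle$ is the line $\xi_f\otimes\ker v_\mu$. The plane $Y$ contains both of these lines, so $Y=\langle\mathbf d_1,\mathbf d_2\rangle$.

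Thus $\pi_\chi(s_{m,3}(z_i))=0$ for $\chi=\chi_{\zeta,h}$. The same holds for all other $\chi$ of conductor $p^m$, since $z_i$ lies in the $\theta$-part. Hence $s_{m,3}(z_i)\in K_{m-1}\otimes E$ for large $m$.

Put $y_i=(1-\varphi)z_i$. Then $s_{m,3}(y_i)$ also lies in $K_{m-1}\otimes E$. Since $\psi y_i=0$, it lies in $\bigoplus_{b=1}^{p-1}\epsilon_m^bK_{m-1}\otimes E$ as well, so it is zero. Therefore $y_1,y_2$ belong to
\[
D'=\{y\in D^\dagger(V):s_{m,3}(y)=0\text{ for all large }m\}.
\]
This is a sub-$(\varphi,\Gamma)$-module, so $D'=D^\dagger(V')$ for a $G_{\QQ_p}$-subrepresentation $V'$ of $V$.

For large $m$, the image under $\iota_m$ of a basis of $D'$ generates $\Fil^0(K_m((t))\otimes D_\dR(V'))$. The weights of $V$ are distinct, so $s_{m,a}$ is non-zero on $D'$ exactly when $w_a$ is a weight of $V'$. Hence $h$ is not a weight of $V'$. On the other hand $\ev_{\zeta,n}(y_i)=\ev_{\zeta,n}(z_i)$. So Lemma \ref{lem:nondeg}, for $n=0$ and $n=h'$, shows that $0$ and $h'$ are weights of $V'$.

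It follows that $D_\cris(V')$ contains $\Fil^{-h'}D_\cris(V)=\xi_f\otimes D_\cris(V_g^*)$. It is stable under $\varphi$, and $\xi_f$ is not an eigenvector. So $V'=V$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:c}
There is $c\in(\Frac\Lambda)^\times$ such that, for all four pairs $I$,
\[
B_I\doteq c\cdot\bigl(C_I(z_1)z_2-C_I(z_2)z_1\bigr).
\]
\end{proposition}

\begin{proof}
Each $C_I$ is non-zero on $N$ by \eqref{eq:nz}, and it kills $B_I\neq0$. So $B_I=c_I(C_I(z_1)z_2-C_I(z_2)z_1)$ for some $c_I\in(\Frac\cH)^\times$, and $C_J(B_I)=c_IP_{I,J}$.

By Theorem \ref{thm:BF}(4), $c_I\doteq c_J$ whenever $I$ and $J$ differ in one entry and $P_{I,J}\neq0$. By \eqref{eq:nz}, this applies to $(\lambda,\mu)$ and $(\lambda,\mu')$ for both $\lambda$. By Lemma \ref{lem:connect}, it applies to $(\alpha,\mu)$ and $(\beta,\mu)$ for some $\mu$. So all $c_I$ are constant multiples of one function $c$. In particular, for $I=(\lambda,\mu)$ and $i=1,2$,
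\begin{equation}\label{eq:hol}
c\,C_I(z_i)\text{ lies in $\cH$ and has order }\leq\ord(\lambda\mu).
\end{equation}

Extend $z_1,z_2$ to independent elements $z_1,\dots,z_4$ of $H$, and let $\delta=\det(C_I(z_i))$. By \eqref{eq:hol} and (R1), $c\delta$ lies in $\cH$ and has order $\leq2h+2h'$. By (R3), $\delta$ equals $\log_{h'}\log_h\log_{h+h'}$ up to $(\Frac\Lambda)^\times$. Hence $|c|_{r_m}\ll1$, and all but finitely many poles of $c$ are points $(\zeta,n)$ with $0\leq n<h+h'$.

At almost all of these points some $C_I(z_i)$ is non-zero, by Lemma \ref{lem:nondeg}(2) and (R2). By \eqref{eq:hol}, $c$ has no pole there. So $c$ has finitely many poles, and its product with a suitable non-zero polynomial lies in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tensor} for non-ordinary $g$]
Take $W=V$ and $z=z_1\otimes z_2-z_2\otimes z_1$. Let $h'\leq n<h$. Then $v_\alpha\otimes v_\mu$ and $v_\alpha\otimes v_{\mu'}$ are coordinates on $\Fil^{-n}D_\cris(V)=\xi_f\otimes D_\cris(V_g^*)$. By (R2), $\exp^*_{\zeta,n}(z)=0$ if and only if $P_{\alpha\mu,\alpha\mu'}(\zeta,n)=0$.

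By Proposition \ref{prop:c}, $C_{\alpha\mu'}(B_{\alpha\mu})\doteq c\,P_{\alpha\mu,\alpha\mu'}$, where $c$ has finitely many zeros and poles. Theorem \ref{thm:BF}(2) completes the proof.
\end{proof}

\appendix

\section{Laurent series of finite order}\label{sec:series}

This appendix contains the two facts about series used in Theorem \ref{thm:gap}. Here $\zeta$ has order $p^m$; the shift of $m$ by one does not affect the estimates. We put $Y=1+X$.

\subsection{Congruences between twists}

\begin{lemma}\label{lem:cong}
Let $E'/\QQ_p$ be finite and $j,n\in\ZZ$. Uniformly in $R\in\cO_{E'}[[X]]$, we have
\[
|R(\zeta,n)|\ll\max\bigl(|R(\zeta,j)|,p^{-m}\bigr).
\]
\end{lemma}

\begin{proof}
After substituting $u^jY$ for $Y$, we may assume $j=0$. Let $\Phi(Y)$ be the minimal polynomial of $\zeta$ over $E'$. There is an integer $c$, depending only on $E'$, with two properties. First, $p^c\cO_{E'(\zeta)}\subseteq\cO_{E'}[\zeta]$, because $\ZZ_p[\zeta]$ is integrally closed and the discriminant of $E'$ is fixed. Second, the roots of $\Phi$ include $\zeta\mu_{p^{m-c}}$ for $m\geq c$.

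The second property gives $|\Phi(\zeta u^n)|\leq|u^{np^{m-c}}-1|\ll p^{-m}$. By the first, $R(\zeta,0)=aR_1(\zeta)$ with $R_1\in\cO_{E'}[Y]$, $a\in\cO_{E'}$ and $|a|\ll|R(\zeta,0)|$. Then $R-aR_1$ is divisible by $\Phi$ in $\cO_{E'}[[X]]$. Evaluating at $(\zeta,n)$ proves the lemma.
\end{proof}

\subsection{Series with bounded values}

Our goal is the following lower bound.

\begin{proposition}\label{prop:series}
Let $F\neq0$ be a Laurent series of finite order over $E$. Suppose that $|F(\zeta,n)|\ll1$ for each integer $n\geq n_0$. Then there is a finite set $S$ of integers $\geq n_0$ such that $\max_{n\in S}|F(\zeta,n)|\gg1$ for almost all $\zeta$.
\end{proposition}

We first show that small values force zeros.

\begin{lemma}\label{lem:zeros}
Let $n_1,\dots,n_s$ be distinct integers. There is $C>0$ with the following property. If $F$ has coefficients in $\QQ_p$, converges on $|X|=r_m$ and satisfies
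\[
Cp^{m(s-1)}\max_i|F(\zeta,n_i)|<|F|_{r_m},
\]
then $F$ has at least $sN_m$ zeros on this circle, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $\varepsilon=\max_i|F(\zeta,n_i)|$. Let $\Phi_i$ be the $p^m$-th cyclotomic polynomial evaluated at $u^{-n_i}Y$. The ring $\ZZ_p[Y]/\Phi_1$ is the ring of integers of $\QQ_p(\zeta)$. So $F=R_1+\Phi_1F_1$, where $F_1$ converges on the circle and $R_1$ is a polynomial whose coefficients have absolute value at most $p\varepsilon$.

For $i>1$ we have $|\Phi_1(\zeta,n_i)|\geq|u^{(n_i-n_1)p^m}-1|\gg p^{-m}$. Hence $|F_1(\zeta,n_i)|\ll p^m\varepsilon$. Repeating this step gives
\[
F=R+\Phi_1\cdots\Phi_sF_s,\qquad|R|_{r_m}\leq Cp^{m(s-1)}\varepsilon<|F|_{r_m}.
\]
So $F$ and $\Phi_1\cdots\Phi_sF_s$ have the same number of zeros on the circle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:series}]
All conjugates of $F$ over $\QQ_p$ satisfy the hypothesis. A lower bound for their product therefore gives one for $F$. So we may assume $E=\QQ_p$.

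Let $e\geq0$ be the least integer such that $F$ has order $\leq e$. If $e=0$, then $1/F$ is bounded near the boundary and we are done. Assume $e\geq1$, and define $a_m$ by $|F|_{r_m}=p^{em+a_m}$. Then $a_m$ is bounded above, while $a_m+m$ is not.

Let $Z_m$ be the number of zeros of $F$ on $|X|=r_m$. Let $i_m$ be the largest exponent of a monomial of $F$ which attains $|F|_{r_m}$, and put $\delta_m=i_mp^{-m}-e$. We have $r_{m+1}/r_m=p^{p^{-m}}$, and the Newton polygon gives $i_m\geq i_{m-1}+Z_m$. Hence
\begin{equation}\label{eq:newton}
a_{m+1}\geq a_m+\delta_m,\qquad p\,\delta_m\geq\delta_{m-1}+p^{1-m}(Z_m-eN_m).
\end{equation}
As $i_m$ is non-decreasing, $\delta_m\geq-e-1$ for large $m$.

By Lemma \ref{lem:zeros} with $s=e$, there is $C_1$ such that $Z_m\geq eN_m$ whenever $m$ is large and $a_m+m>C_1$. Choose a large $m_1$ with $a_{m_1}+m_1>C_1+2(e+1)$. We claim that for all $m\geq m_1$
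\[
a_m\geq a_{m_1}-2(e+1),\qquad\delta_m\geq-(e+1)p^{m_1-m}.
\]
This is clear for $m=m_1$. Suppose it holds up to $m-1$. Summing the first inequality of \eqref{eq:newton} gives the bound for $a_m$. Then $a_m+m>C_1$, so $Z_m\geq eN_m$. The second inequality now gives $\delta_m\geq\delta_{m-1}/p$, which proves the claim.

In particular $|F|_{r_m}\gg p^{em}$. The partial sums of $\sum\delta_m$ are bounded above by \eqref{eq:newton}, and its negative terms are summable. So $\delta_m\to0$. The second inequality of \eqref{eq:newton} then shows that $Z_m<(e+1)N_m$ for large $m$. Apply Lemma \ref{lem:zeros} with $s=e+1$ and $S=\{n_0,\dots,n_0+e\}$. We obtain
\[
\max_{n\in S}|F(\zeta,n)|\geq C^{-1}p^{-em}|F|_{r_m}\gg1.\qedhere
\]
\end{proof}

\begin{thebibliography}{BLLV}

\bibitem[Be02]{Be02} L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).

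\bibitem[Be05]{Be05} L.~Berger, \emph{Repr\'esentations de de Rham et normes universelles}, Bull. Soc. Math. France 133 (2005).

\bibitem[BK]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BL]{BL} K.~B\"uy\"ukboduk and A.~Lei, \emph{Iwasawa theory of elliptic modular forms over imaginary quadratic fields at non-ordinary primes}, Int. Math. Res. Not. (2021); arXiv:1605.05310.

\bibitem[BLLV]{BLLV} K.~B\"uy\"ukboduk, A.~Lei, D.~Loeffler and G.~Venkat, \emph{Iwasawa theory for Rankin--Selberg products of $p$-non-ordinary eigenforms}, Algebra Number Theory 13 (2019); arXiv:1802.04419.

\bibitem[CC98]{CC98} F.~Cherbonnier and P.~Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).

\bibitem[CC99]{CC99} F.~Cherbonnier and P.~Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. 12 (1999).

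\bibitem[CE]{CE} R.~Coleman and B.~Edixhoven, \emph{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. 310 (1998).

\bibitem[DJR]{DJR} M.~Dimitrov, F.~Januszewski and A.~Raghuram, \emph{$L$-functions of $\mathrm{GL}_{2n}$: $p$-adic properties and non-vanishing of twists}, Compos. Math. 156 (2020).

\bibitem[GPR]{GPR} A.~Graham, V.~Pilloni and J.~Rodrigues Jacinto, \emph{$p$-adic interpolation of Gauss--Manin connections on nearly overconvergent modular forms and $p$-adic $L$-functions}, Compos. Math. (2025).

\bibitem[Hi]{Hi} H.~Hida, \emph{A $p$-adic measure attached to the zeta functions associated with two elliptic modular forms I}, Invent. Math. 79 (1985).

\bibitem[Ja]{Ja} F.~Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

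\bibitem[KLZ]{KLZ} G.~Kings, D.~Loeffler and S.~L.~Zerbes, \emph{Rankin--Eisenstein classes and explicit reciprocity laws}, Cambridge J. Math. 5 (2017).

\bibitem[LLZ]{LLZ} A.~Lei, D.~Loeffler and S.~L.~Zerbes, \emph{Coleman maps and the $p$-adic regulator}, Algebra Number Theory 5 (2011).

\bibitem[Lo]{Lo} D.~Loeffler, \emph{A note on $p$-adic Rankin--Selberg $L$-functions}, Canad. Math. Bull. 61 (2018); arXiv:1704.04049.

\bibitem[LZ14]{LZ14} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory and $p$-adic $L$-functions over $\ZZ_p^2$-extensions}, Int. J. Number Theory 10 (2014).

\bibitem[LZ16]{LZ16} D.~Loeffler and S.~L.~Zerbes, \emph{Rankin--Eisenstein classes in Coleman families}, Res. Math. Sci. 3 (2016), no.~29.

\bibitem[Pa]{Pa} A.~Panchishkin, \emph{Le prolongement $p$-adique analytique des fonctions $L$ de Rankin}, C. R. Acad. Sci. Paris 295 (1982).

\bibitem[PR]{PR} B.~Perrin-Riou, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques sur un corps local}, Invent. Math. 115 (1994).

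\bibitem[RY]{RY} M.~Radziwi\l\l\ and L.~Yang, \emph{Non-vanishing of twists of $\mathrm{GL}_4(\mathbb A_\QQ)$ $L$-functions}, arXiv:2304.09171.

\bibitem[Roc]{Roc} R.~Rockwood, \emph{Plus/minus $p$-adic $L$-functions for $\mathrm{GL}_{2n}$}, Ann. Math. Qu\'ebec 47 (2023).

\bibitem[Ro84]{Ro84} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[Ro88]{Ro88} D.~Rohrlich, \emph{$L$-functions and division towers}, Math. Ann. 281 (1988).

\end{thebibliography}

\end{document}
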